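# Two random binary trees agree on $\Theta(n^\beta)$ leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum agreement subtree of two independent uniform binary trees with $n$ labelled leaves has size of order $n^\beta$, for a constant $\beta$. This establishes the power law expected in work of Bryant, McKenzie and Steel and of Aldous, and shows that it has no logarithmic correction. We also obtain non-asymptotic bounds on both tails, and show that the standard deviation has the same order as the mean.

The proof adapts the doubling and telescoping argument by which Addario-Berry and Donderwinkel bounded the heights of random trees. Here the quantity that telescopes is the cost of describing where a common subtree lies.

## 1. Introduction

The subject of this paper is the growth rate of the largest common subtree of two independent random trees. The results come first; earlier work is discussed in Section 1.2 and open questions in Section 4.

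A *cladogram* on a finite set is an unrooted tree whose leaves are labelled by that set and whose other vertices have degree three. For a set $S$ of leaves of a cladogram $T$, let $T|_S$ be the subtree spanned by $S$, with vertices of degree two suppressed. Let $T,T'$ be independent uniform cladograms on $\{0\}\cup[n]$, and put
$$M_n=\max\{|S|:S\subset[n],\ T|_S=T'|_S\}.$$
Restrictions of uniform cladograms are uniform. So $M_n$ is the size of the *maximum agreement subtree* of two independent uniform cladograms on $[n]$, a standard measure of similarity in phylogenetics. Throughout, $c$ and $C$ denote positive absolute constants which may change from line to line.

**Theorem 1.** *There is $\beta\in(0,1/2)$ such that $cn^\beta\le \mathbf E M_n\le Cn^\beta$ for all $n\ge1$.*

The growth of $M_n$ was first studied in [8], and is among the open problems listed by Aldous [4]. To our knowledge, even the convergence of $\log \mathbf EM_n/\log n$ was not known. We do not determine $\beta$. The results of [7, 11] place it in $[0.4464,1/2)$.

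Theorem 1 follows immediately from the next result.

**Theorem 2.** *With the same $\beta$, for all $n\ge1$ and $x\ge1$,*
$$\mathbf P(M_n\ge xn^\beta)\le Ce^{-cx^{2/3}},\qquad \mathbf P(M_n\le n^\beta/x)\le Ce^{-cx}.$$

Regarding the leaf $0$ as a root turns $T,T'$ into uniform *rooted cladograms* on $[n]$. The corresponding statistic is
$$R_n=\max\{|S|:S\subset[n],\ T|_{S\cup\{0\}}=T'|_{S\cup\{0\}}\}\le M_n .$$

**Theorem 3.** *With the same $\beta$, for all $n\ge1$ and $x\ge1$,*
$$\mathbf P(R_n\ge xn^\beta)\le Ce^{-cx},\qquad \mathbf P(R_n\le n^\beta/x)\le Ce^{-cx}.$$

These estimates cannot be sharpened to a law of large numbers.

**Corollary 4.** *For all sufficiently large $n$, $cn^{2\beta}\le\operatorname{Var}M_n\le Cn^{2\beta}$.*

### 1.1. Trees coded by Brownian motion

We derive these results from a theorem about a model with exact scale invariance.

A *clade* of a rooted tree is the set of leaves descending from a vertex. For a continuous function $f$, let $m_f(x,y)$ be the minimum of $f$ between $x$ and $y$. Write $xy|z$ if
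$$m_f(x,y)>\max(m_f(x,z),m_f(y,z)).$$

Suppose that $x_1<\dots<x_k$, and that the minima of $f$ over the $k-1$ gaps are distinct and are not attained at any $x_i$. Splitting the points at the lowest gap and recursing gives a rooted binary tree. In this tree, $xy|z$ holds exactly when some clade contains $x$ and $y$ but not $z$, and these relations determine the tree. The supposition holds almost surely for a Brownian motion or excursion sampled at independent uniform times.

Let $B,B'$ be independent Brownian motions, and let $\Pi_t$ be an independent Poisson process of intensity $t$ on $[0,1)^2$. A finite subset of $[0,1)^2$ *agrees* if any three of its points can be named $u,v,w$ so that $u_1v_1|w_1$ for $B$ and $u_2v_2|w_2$ for $B'$. Let $Z(t)$ be the largest size of an agreeing subset of $\Pi_t$. It is stochastically increasing in $t$.

We use the norm $\|X\|_\psi=\inf\{\lambda>0:\mathbf Ee^{|X|/\lambda}\le2\}$. It dominates $\mathbf E|X|$, does not increase under conditional expectation, and satisfies $\mathbf P(|X|> x\|X\|_\psi)\le2e^{-x}$. The maximum of $k$ variables of norm at most one has norm at most $C\log(2k)$.

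**Theorem 5.** *There are $\beta\in(1/3,1/2]$ and $\delta>0$ such that for all $t\ge1$,*
$$\|Z(t)\|_\psi\le Ct^\beta,\qquad \mathbf P(Z(t)\ge ct^\beta)\ge\delta .$$

The following proposition carries estimates from $Z$ to $R_n$.

**Proposition 6.** *For all $n\ge1$ and $y>0$,*
$$\mathbf P(R_n\ge y)\le C\,\mathbf P(Z(8n)\ge y),\qquad \mathbf P(R_n<y)\le C\,\mathbf P(Z(n/18)<y).$$

*Proof.* A standard Brownian excursion sampled at $n$ independent uniform times codes a uniform rooted cladogram on $[n]$; see [3, 12]. The other facts about excursions used below are standard [14, Chapter XII].

Consider the excursion of $B$ above its running minimum that straddles time $1/2$. Given its endpoints, it is a rescaled standard excursion. With positive probability, this excursion and the corresponding one of $B'$ both lie in $[0,1]$ and have length at least $1/2$. The product of the two excursion intervals then contains at least $n$ points of $\Pi_{8n}$ with probability at least $1/2$. Choosing $n$ of them in random order gives two independent uniform rooted cladograms. This proves the first bound.

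For the second, let $\mathrm e$ be a standard excursion and let $\rho(x)=xe^{-3x^2/2}$. For a non-negative functional $\varphi$ of paths on $[0,1/3]$,
$$\mathbf E\varphi(\mathrm e(\tfrac13+\cdot))=C\int_0^\infty\rho(x)\,\mathbf E\big[\varphi(x+B)\,\rho(x+B(\tfrac13))\,\mathbf 1_{\{x+\min_{[0,1/3]}B>0\}}\big]\,dx .$$
As $\rho$ is bounded and integrable, the increments of $\mathrm e$ on $[1/3,2/3]$ have bounded density with respect to those of Brownian motion.

Define $\tilde Z$ like $Z(n/2)$, but using two independent standard excursions. Restricting to the square $[1/3,2/3]^2$ and rescaling gives $\mathbf P(\tilde Z<y)\le C\,\mathbf P(Z(n/18)<y)$. Finally, $\Pi_{n/2}$ has at most $n$ points with probability at least $1/2$, so $\mathbf P(R_n<y)\le2\,\mathbf P(\tilde Z<y)$. ∎

### 1.2. Related work

Bryant, McKenzie and Steel [8] proved that $\mathbf EM_n=O(\sqrt n)$, and their simulations suggested a power law with exponent close to $1/2$. Bernstein, Ho, Long, Steel, St. John and Sullivant [6] gave a lower bound of order $n^{1/8}$. By a recursive construction, Aldous [5] proved that
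$$\liminf_{n\to\infty}\frac{\log \mathbf EM_n}{\log n}\ge\frac{\sqrt3-1}2>\frac13, \tag{1.1}$$
and Khezeli [11] raised this bound to $0.4464$. Confirming a prediction of Aldous, Budzinski and Sénizergues [7] proved that for some $\varepsilon>0$,
$$\mathbf P(M_n\ge n^{1/2-\varepsilon})\to0 . \tag{1.2}$$
These are the strongest earlier bounds we know. We use (1.1) and (1.2) as inputs.

Sharper results exist for neighbouring problems. The order is $\sqrt n$ when the two trees are random labellings of one shape [13]. For increasing subsequences of Brownian separable permutons, an optimization problem on a single random tree, the exponent and the scaling limit were found in [2].

Our starting point is the work of Addario-Berry and Donderwinkel [1]. They grow a random tree one branch at a time by the Foata–Fuchs bijection, inspect it at a doubling sequence of stages, and bound its height by a telescoping sum. Each stage is estimated on its own scale, so no logarithm is lost.

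We apply this scheme to a pair of trees, with a Brownian coding in place of the bijection. Stage $j$ corresponds to the subtrees spanned by about $2^j$ random leaves. Suppose the position of a common subtree is known at the resolution of stage $j$. We show that the information needed to reach stage $j+1$ is controlled by the agreement present up to stage $j$. The total cost is then of the order of the agreement at the last stage, whereas a direct union bound loses a logarithm. We also use the height bound of [1] to pass from rooted to unrooted trees.

Some other ingredients are borrowed. Splitting trees into regions with at most two boundary points, and weighting a pair of regions by the product of their masses, are central to [5, 7, 11]. Lemma 7 is a counting argument of the kind used for greedy lattice animals [9].

### 1.3. Outline

Section 2 proves Theorem 5, by showing that the growth of $Z$ is both submultiplicative and supermultiplicative up to constants. Section 3 deduces Theorems 2 and 3 and Corollary 4. Section 4 lists open questions.

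## 2. Proof of Theorem 5

The proofs of Proposition 8 and Lemma 11 are deferred to Section 2.1.

A *box* is a product $Q=I\times I'$ of subintervals of $[0,1)$. A family of boxes is *separated* if the first factors are pairwise disjoint and so are the second factors. It is *compatible* if, in addition, any three points taken from three different boxes agree. Compatibility depends only on $B$ and $B'$.

When $t$ is fixed, let $Z[Q]$ be the largest size of an agreeing subset of $\Pi_t\cap Q$. It depends only on $\Pi_t\cap Q$, the increments of $B$ on $I$ and the increments of $B'$ on $I'$. Hence these variables are independent over any fixed separated family. By Brownian scaling in each coordinate, $Z[Q]$ has the law of $Z(t|Q|)$, where $|Q|$ is the area.

A *dyadic box* is a product of two half-open dyadic intervals, possibly of different lengths. It has four *halves*, two in each direction. A *scaffold* is a finite set of dyadic boxes that contains $[0,1)^2$, and in which every other member is a half of a member. The *cost* of a non-empty family of dyadic boxes is the least size of a scaffold containing it. The empty family has cost zero.

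**Lemma 7.** *Let $\xi(\mathcal F)$ be random variables indexed by a deterministic collection of non-empty finite families of dyadic boxes. Suppose that $\mathbf Ee^{\xi(\mathcal F)}\le2^{|\mathcal F|}$ for each $\mathcal F$. Then there is $W\ge0$ with $\|W\|_\psi\le1$ such that, for all these families,*
$$\xi(\mathcal F)\le5\operatorname{cost}(\mathcal F)+W.$$

*Proof.* A scaffold is determined by going through its members in order of decreasing area and recording which halves of each are members. So there are at most $16^k$ scaffolds of size $k$, and at most $32^k$ families of cost $k$. Let $W$ be the positive part of $\sup_{\mathcal F}(\xi(\mathcal F)-5\operatorname{cost}(\mathcal F))$. Then $\mathbf Ee^W\le1+\sum_{k\ge1}(64e^{-5})^k<2$. ∎

The next proposition contains the telescoping argument. It covers any agreeing set at a cost governed by the sizes of compatible families at the earlier stages.

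**Proposition 8.** *Almost surely, for each non-empty agreeing set $S\subset\Pi_t$ there are non-negative integers $y_0=1,y_1,y_2,\dots$ such that the following holds for every $J\ge0$, where*
$$H_J=H_J(S)=\sum_{j=0}^J(J-j+1)\,y_j .$$

*(a) There is a compatible family of $y_J$ dyadic boxes of area $2^{-J-6}$, with cost at most $86H_J$.*

*(b) All but at most $2H_J$ points of $S$ are covered by at most $5H_J$ sets $A_k\times A_k'$ with these properties.*

- *The sets $A_k$ are pairwise disjoint, as are the sets $A'_k$. Each is a union of at most two open intervals.*
- *There are integers $r_k,r_k'\ge0$ with $r_k+r'_k=J$, $|A_k|\le2^{-r_k}$ and $|A'_k|\le2^{-r'_k}$.*
- *Let $\mathcal D_J$ be the family of dyadic boxes which, for some $k$, have side lengths $(2^{-r_k},2^{-r'_k})$ and meet $A_k\times A'_k$. Then $\operatorname{cost}(\mathcal D_J)\le80H_J$.*

Write
$$Z_j=Z(2^j),\qquad F_j=\mathbf E[Z_j\mid B,B'],\qquad b_j=\|Z_j\|_\psi,\qquad b^*_\ell=\max_{0\le j\le\ell}2^{(\ell-j)/4}b_j .$$
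These norms are positive, and they are finite because $Z_j$ is bounded by a Poisson variable. For $j\le\ell$ we have $b_j\le b_j^*\le2^{-(\ell-j)/4}b^*_\ell$.

Part (a) gives two bounds on $H_J$. First, a separated family satisfies $\sum|Q|^{1/2}\le1$ by the Cauchy–Schwarz inequality. So $y_j\le8\cdot2^{j/2}$, and
$$H_J\le C2^{J/2}. \tag{2.1}$$

Second, fix $B,B'$ and the family from (a) at stage $j$. A fresh Poisson process of intensity $2^j$ hits each of its boxes with probability $1-e^{-1/64}>1/65$. Taking one point from each box that is hit gives an agreeing set. Thus $y_j\le65F_j$, and for every $S$,
$$H_J\le G_J:=65\sum_{j=0}^J(J-j+1)F_j,\qquad \|G_J\|_\psi\le65\,b_J^*\sum_{i\ge0}(i+1)2^{-i/4}\le Cb_J^* . \tag{2.2}$$

We next count the points inside the cover.

**Proposition 9.** *Let $J,N\ge0$ be integers and let $t=2^{J+N}$. There is $W\ge0$ with $\|W\|_\psi\le1$ such that, almost surely, every non-empty agreeing set $S\subset\Pi_t$ satisfies*
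$$|S|\le Cb_N^*\,(H_J(S)+W).$$

*Proof.* Write $H=H_J(S)$ and take the cover from Proposition 8(b).

Consider an open interval of length at most $2^{-r}$. It has at most two maximal dyadic subintervals of each length. It is covered by those of lengths $2^{-r-i}$, $0\le i\le N$, together with at most two dyadic intervals of length $2^{-r-N}$ at its ends. Applying this to $A_k$ and $A'_k$, we cover $A_k\times A'_k$ by boxes of two kinds.

- For each $0\le i,i'\le N$, there are at most $16$ *inner boxes* of type $(i,i')$. They are contained in $A_k\times A'_k$, and each arises from a member of $\mathcal D_J$ by $i+i'$ halvings.
- There are at most $32$ *border boxes*. Each is the product of an end interval in one coordinate with a dyadic interval of length $2^{-r_k}$ or $2^{-r'_k}$, as appropriate, in the other. It arises from a member of $\mathcal D_J$ by $N$ halvings, so it has area $1/t$.

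Fix a type and put $s=i+i'\le2N$. Divide the inner boxes of this type into $16$ families, each with at most one box for every $k$. Each family is separated and has cost at most $(80+5s)H$.

Any fixed box $Q$ of area $2^{-J-s}$ satisfies
$$\|Z[Q]\|_\psi\le b_{\max(N-s,0)}\le2^{-s/8}b^*_N .$$
Apply Lemma 7 to all separated families of dyadic boxes of this area, with $\xi(\mathcal F)=\sum_{Q\in\mathcal F}Z[Q]/(2^{-s/8}b_N^*)$. Call the resulting variable $W_s$. Since $|S\cap Q|\le Z[Q]$, the number of points of $S$ in inner boxes is at most
$$\sum_{s=0}^{2N}16(s+1)\,2^{-s/8}\,b_N^*\,\big(5(80+5s)H+W_s\big).$$

For a fixed family $\mathcal F$ of boxes of area $1/t$, separated or not, the number of points of $\Pi_t$ in its union is Poisson with mean at most $|\mathcal F|$. As $e^{1/2}-1<\log2$, Lemma 7 applies to half this number, and gives a variable $W'$. There are at most $160H$ border boxes, and together they have cost at most $(80+160N)H$. They therefore contain at most $10(80+160N)H+2W'$ points.

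Add these two bounds and the $2H$ uncovered points, and note that $N+1\le C2^{N/4}b_0\le Cb^*_N$. The result follows, with $W$ a weighted average of $W'$ and the $W_s$. ∎

By Proposition 9 and (2.2), $b_{J+N}\le Cb_J^*b^*_N$. Any $j\le J+N$ can be written as $j_1+j_2$ with $j_1\le J$ and $j_2\le N$, so also $b^*_{J+N}\le Cb^*_Jb^*_N$. Fekete's lemma now gives
$$\beta:=\lim_{\ell\to\infty}\frac{\log_2b_\ell^*}{\ell}\ \text{ exists},\qquad\text{and}\qquad b_\ell^*\ge c\,2^{\beta\ell}\ \text{ for all }\ell. \tag{2.3}$$

Proposition 9 with $N=0$, together with (2.1), shows that $\beta\le1/2$. For a lower bound, root the two cladograms on $[n+1]$ at each leaf in turn. This shows that $M_{n+1}-1$ is at most the maximum of $n+1$ variables distributed as $R_n$. By Proposition 6,
$$\mathbf EM_{n+1}\le1+C\log(2n+2)\,\|Z(8n)\|_\psi ,$$
so $\beta>1/3$ by (1.1).

It remains to reverse the inequality in (2.3), and to show that the norm reflects typical values. Call $\ell$ a *record* if $b_\ell^*=b_\ell$. Records satisfy $b_\ell\ge2^{\ell/4}b_0$.

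**Proposition 10.** *There are constants $\delta,c_1,C_1>0$ such that the following holds for every sufficiently large record $\ell$.*

*(i) $\mathbf P(Z_\ell\ge 2b_\ell/5)\ge3\delta$.*

*(ii) With probability at least $2\delta$, there is a compatible family of at least $c_1b_\ell$ dyadic boxes of area $2^{-\ell-6}$, with cost at most $C_1b_\ell$.*

*Proof.* For $J\le\ell$, Proposition 9 and (2.1) give
$$Z_\ell/b_\ell\le C2^{-J/4}(2^{J/2}+W).$$
Fix $J$ so that $C2^{-J/4}\le1/2$. Then $X=\exp(Z_\ell/b_\ell)$ satisfies $\mathbf EX^2\le2\exp(2^{J/2})$, while $\mathbf EX=2$ by the definition of $b_\ell$. Hence
$$\tfrac12\le\mathbf E[X\mathbf 1_{\{X\ge3/2\}}]\le\big(\mathbf EX^2\cdot\mathbf P(X\ge3/2)\big)^{1/2}.$$
Since $\log(3/2)>2/5$, this proves (i).

For (ii), let $S$ be a largest agreeing subset of $\Pi_{2^\ell}$. Proposition 9 with $N=0$ gives $Z_\ell\le C_0(H_\ell(S)+W)$ for a constant $C_0$. By Markov's inequality and the bound $\mathbf EF_j\le2^{-(\ell-j)/4}b_\ell$, there is an integer $L$, independent of $\ell$, such that with probability at least $1-\delta$,
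$$W\le L,\qquad G_\ell\le Lb_\ell,\qquad65\sum_{j<\ell-L}(\ell-j+1)F_j\le\frac{b_\ell}{10C_0}.$$

Suppose these inequalities hold, that $Z_\ell\ge2b_\ell/5$, and that $\ell$ is large enough that $L\le \min(\ell,b_\ell/(10C_0))$. Then
$$\sum_{j=\ell-L}^{\ell}(\ell-j+1)y_j\ge\frac{b_\ell}{5C_0}.$$
So some $j\in[\ell-L,\ell]$ has $y_j\ge b_\ell/(5C_0(L+1)^2)$. Take the family from Proposition 8(a) at stage $j$, and shrink each of its boxes by $\ell-j$ halvings. It remains compatible, and its cost is at most $(86+L)H_\ell\le(86+L)Lb_\ell$. ∎

We will place an agreeing set in most boxes of this family. For their union to agree, each set must look like a single leaf from outside its box.

Let $S$ be a non-empty finite subset of $I\times I'$, and let $[u,v]$ be the interval spanned by its first coordinates. Call $S$ *sealed* in $I\times I'$ if the closure of $I$ contains points $x_-<u$ and $x_+>v$ with $B(x_\pm)<m_B(u,v)$, and the analogous condition holds for $B'$ and $I'$.

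**Lemma 11.** *For every $\eta>0$ there is an integer $K$ with the following property. Suppose that $s,y>0$ and $\mathbf P(Z(s)\ge y)\ge\delta$, and that $Q$ is a box with $t|Q|=2^Ks$. Then with probability at least $1-\eta$, $\Pi_t\cap Q$ has an agreeing subset of size at least $y$ that is sealed in $Q$.*

*Proof of Theorem 5.* Put $\Lambda=2(5C_1+1)/c_1$, and take $K$ from Lemma 11 with $\eta=e^{-\Lambda}$. We claim that for every sufficiently large record $\ell$, every $i\ge0$ and every $y>0$,
$$\mathbf P(Z_i\ge y)\ge\delta\quad\Longrightarrow\quad\mathbf P\big(Z_{i+\ell+K+6}\ge\tfrac12c_1b_\ell\,y\big)\ge\delta . \tag{2.4}$$

Let $t=2^{i+\ell+K+6}$. Call a dyadic box of area $2^{-\ell-6}$ *good* if it contains a set as in Lemma 11, and *bad* otherwise. Each box is bad with probability at most $e^{-\Lambda}$, and these events are independent over a separated family. So Lemma 7 applies to separated families, with $\xi$ equal to $\Lambda$ times the number of bad boxes. For large $\ell$, the resulting variable $W$ is at most $b_\ell$ with probability at least $1-\delta$.

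Hence, with probability at least $\delta$, the family in Proposition 10(ii) exists and has at most $(5C_1+1)b_\ell/\Lambda=c_1b_\ell/2$ bad boxes. Choose a sealed agreeing set of size at least $y$ in each of its good boxes. To see that the union agrees, consider three of its points.

- If they lie in one box, they agree by construction.
- If they lie in three boxes, they agree by compatibility.
- If $u,v$ lie in one box and $w$ in another, sealing and separation give $u_1v_1|w_1$ and $u_2v_2|w_2$.

This proves (2.4).

We have $\mathbf P(Z_0\ge1)=1-e^{-1}\ge\delta$. Iterating (2.4) $k$ times therefore gives $b_{k(\ell+K+6)}\ge\delta(c_1b_\ell/2)^k$. Take $k$th roots and let $k\to\infty$. By (2.3),
$$c_1b_\ell/2\le2^{\beta(\ell+K+6)} .$$
Thus $b_\ell\le C2^{\beta\ell}$ for every record $\ell$, after enlarging $C$ to cover the small ones.

Now let $\ell$ be arbitrary, and let $j$ attain the maximum that defines $b_\ell^*$. Then $j$ is a record, so
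$$c\,2^{\beta\ell}\le b_\ell^*=2^{(\ell-j)/4}b_j\le C\,2^{\beta\ell}\,2^{-(\beta-1/4)(\ell-j)} .$$
As $\beta>1/4$, it follows that $b_\ell\le C2^{\beta\ell}$, that $\ell-j\le C$, and that $b_j\ge c2^{\beta\ell}$. For large $\ell$, Proposition 10(i) applied to $j$ then gives $\mathbf P(Z_\ell\ge c2^{\beta\ell})\ge\delta$. For bounded $\ell$ the same holds because $\mathbf P(Z_\ell\ge1)\ge\delta$. Monotonicity extends both estimates to all $t\ge1$. ∎

### 2.1. The deferred proofs

*Proof of Proposition 8.* Both coordinates of $S$ code the same rooted binary tree. Draw it with the root at the top, and add a root edge above the top vertex. Each point of $S$ corresponds to a leaf edge. For an edge $e$, let $D(e)$ consist of $e$ and all edges below it.

A *piece* is a set of edges of the form $D(e)$, or $D(e)\setminus D(f)$ with $f$ strictly below $e$. We call $e$ its *top* and $D(f)$ its *hole*.

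*Step 1: intervals attached to pieces.* For the root edge let $I(e)=(0,1)$. For any other edge $e$, let $h$ be the minimum of $B$ over the interval spanned by the first coordinates of the leaves below the upper endpoint of $e$. Let $I(e)$ be the component of $\{x\in(0,1):B(x)>h\}$ that contains the first coordinates of the leaves below $e$.

Then $I(f)\subset I(e)$ if $f\in D(e)$, and incomparable edges have disjoint intervals. Moreover,
$$x,y\in I(e),\ z\in(0,1)\setminus I(e)\quad\Longrightarrow\quad xy|z\ \text{ for }B. \tag{2.5}$$

For a piece $U$, let $A(U)$ be $I(e)$ or $I(e)\setminus\overline{I(f)}$, according to its form. This is a union of at most two open intervals. If $U\subset D(g)$ then $A(U)\subset I(g)$. If $U$ is disjoint from $D(g)$ then $A(U)$ is disjoint from $I(g)$. It follows that $U\mapsto A(U)$ preserves inclusion and disjointness.

Define $A'(U)$ in the same way from $B'$. A point of $S$ whose leaf edge lies in $U$ belongs to $A(U)\times A'(U)$.

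*Step 2: disjoint pieces give compatible boxes.* Given three disjoint pieces, we claim that some $D(g)$ contains two of them and is disjoint from the third.

If their tops are pairwise incomparable, this holds because the tree is binary. Otherwise one piece $U_2$ lies in the hole $D(f)$ of another piece $U_1=D(e)\setminus D(f)$. If the top of the third piece $U_3$ lies in $D(e)$, then $U_3\subset D(f)$, and we take $g=f$. If it does not, then $e$ is either incomparable with the top of $U_3$ or lies in the hole of $U_3$. In both cases $U_3$ is disjoint from $D(e)$, and we take $g=e$.

By the claim and (2.5), choosing one box inside $A(U)\times A'(U)$ for each member of a disjoint collection of pieces gives a compatible family.

*Step 3: splitting a piece.* We show that after deleting at most two edges, any piece $U$ can be partitioned into at most five pieces $V$, each with $|A(V)|\le|A(U)|/2$.

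Let $e$ be the top of $U$. Let $g$ be a lowest edge of $U$ with $|A(U\cap D(g))|>|A(U)|/2$. If $U$ has a hole $D(f)$, let $\tilde g$ be the lowest edge with $f,g\in D(\tilde g)$. Otherwise let $\tilde g=g$. Delete $g$ and $\tilde g$. What remains is partitioned by the non-empty sets among the following:

- $D(e)\setminus D(\tilde g)$;
- $U\cap D(g_1)$ and $U\cap D(g_2)$, where $g_1,g_2$ are the children of $g$, if it has any;
- when $\tilde g\ne g$, the sets $D(\tilde g_1)\setminus D(f)$ and $D(\tilde g_2)\setminus D(g)$, where $\tilde g_1,\tilde g_2$ are the children of $\tilde g$ leading to $f$ and to $g$.

The sets in the second item satisfy the required bound because $g$ is lowest. The others satisfy it because they are disjoint from $D(g)$.

*Step 4: the stages.* We build disjoint collections of pieces $\mathcal P_0,\mathcal P_1,\dots$. Each $U\in\mathcal P_j$ carries a pair $(r,r')$ with
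$$r+r'=j,\qquad |A(U)|\le2^{-r},\qquad|A'(U)|\le2^{-r'}.$$
The collection $\mathcal P_0$ consists of the whole tree, with the pair $(0,0)$. Call $U\in\mathcal P_j$ *large* if $|A(U)|>2^{-r-1}$ and $|A'(U)|>2^{-r'-1}$. Let $y_j$ be the number of large pieces in $\mathcal P_j$, so that $y_0=1$.

A piece that is not large passes to $\mathcal P_{j+1}$ unchanged. One of $r,r'$ is increased by one, chosen so that the inequalities persist. A large piece is split as in Step 3, and its parts enter $\mathcal P_{j+1}$ with the pair $(r+1,r')$.

Thus $|\mathcal P_{j+1}|-|\mathcal P_j|\le4y_j$. Telescoping gives $|\mathcal P_j|\le5\sum_{i\le j}y_i$, and hence
$$\sum_{j=0}^J|\mathcal P_j|\le5H_J .$$
At most $2H_J$ edges are deleted before stage $J$. So the sets $A(U)\times A'(U)$, for $U\in\mathcal P_J$, cover all but at most $2H_J$ points of $S$.

Each $U\in\mathcal P_j$ contributes at most $16$ boxes to $\mathcal D_j$, since an interval of length at most $2^{-r}$ meets at most two dyadic intervals of length $2^{-r}$. Every member of $\mathcal D_{j+1}$ is a half of a member of $\mathcal D_j$. Therefore $\mathcal D_0\cup\dots\cup\mathcal D_J$ is a scaffold of size at most $80H_J$. This proves (b).

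If $U\in\mathcal P_J$ is large, then $A(U)$ contains an interval of length greater than $2^{-r-2}$, and hence a dyadic interval of length $2^{-r-3}$. The same holds for $A'(U)$, with $r'$. So $A(U)\times A'(U)$ contains a dyadic box of area $2^{-J-6}$, which arises from a member of $\mathcal D_J$ by six halvings. These boxes are compatible by Step 2, and their cost is at most $80H_J+6y_J\le86H_J$. This proves (a). ∎

*Proof of Lemma 11.* Take $K=2k$ and cut each side of $Q$ into $2^k$ equal intervals, of lengths $d$ and $d'$ respectively. On each side form $\lfloor2^k/3\rfloor$ disjoint groups of three consecutive intervals. Pair the groups of the two sides in order, and regard each pair as a trial.

In one trial, consider the product of the two middle intervals. Choose $D=D(\delta)$ large. Then with probability at least $\delta/2$, this box contains an agreeing set of size at least $y$, and the oscillations of $B$ and $B'$ on its sides are at most $D\sqrt d$ and $D\sqrt{d'}$.

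Suppose also that, moving away from the middle, $B$ drops by more than $D\sqrt d$ across each of its two outer intervals, and $B'$ drops by more than $D\sqrt{d'}$ across each of its own. Then the set is sealed in $Q$. These four increments are independent of the previous event, so a trial succeeds with probability bounded below in terms of $\delta$ alone. The trials are independent, and it suffices to take $k$ large. ∎

## 3. Rooted and unrooted cladograms

*Proof of Theorem 3.* Theorem 5 and Proposition 6 give the upper tail, and hence
$$\|R_n\|_\psi\le Cn^\beta. \tag{3.1}$$

For a positive integer $q\le\sqrt t$, apply Theorem 5 in the $q$ diagonal squares of side $1/q$. They are separated, so
$$\mathbf P\big(Z(t)<c(t/q^2)^\beta\big)\le(1-\delta)^q .$$
Since $R_n\ge1$, we may assume that $x\le n^\beta$. Take $t=n/18$ and $q=\lfloor c'x^{1/(2\beta)}\rfloor$, with $c'$ a small constant. If $q=0$ then $x$ is bounded and there is nothing to prove. Otherwise Proposition 6 gives $\mathbf P(R_n\le n^\beta/x)\le C(1-\delta)^q$. This is enough, because $\beta\le1/2$. ∎

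As $M_n\ge R_n$, the lower tail in Theorem 2 follows, and (1.2) then shows that $\beta<1/2$.

The upper tail needs more work, because an unrooted common subtree may meet the two roots in different places. We will cut it along the path between those places.

View $T$ as a rooted binary tree with $n\ge2$ leaves. For an internal vertex $v$, delete all vertices on the path from the root to $v$, including $v$. Let $\mathcal C(v)$ be the resulting partition of $[n]$ into clades. Let $N_s$ be the maximum, over $v$, of the number of members of $\mathcal C(v)$ with at least $s$ leaves. Define $\mathcal C'(v')$ and $N'_s$ in the same way for $T'$. We write $\|\cdot\|_q$ for the $L^q$ norm.

**Lemma 12.** *For $1\le s\le n$ and $q\ge1$, $\|N_s\|_q\le C\sqrt{qn/s}$.*

*Proof.* Sample $k=\lceil n/s\rceil$ distinct leaves uniformly, and let $h$ be the height of the rooted tree they induce. That tree is a uniform rooted cladogram. The case of binary degree sequences in [1, Theorem 6] gives
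$$\mathbf P\big(h\ge x\sqrt{2k-1}\big)\le5\exp(-x^2/2^{12})\qquad\text{for all }x>0 .$$
The sample hits each clade with at least $s$ leaves with probability at least $1/2$. If it hits $i$ members of $\mathcal C(v)$, then $h\ge i-1$. So $N_s\le2\,\mathbf E[h+1\mid T]$, and Jensen's inequality completes the proof. ∎

*Proof of Theorem 2.* Generate each rooted tree as a uniform plane binary tree with an independent uniform labelling of its leaves. Given the unlabelled trees, the number $X$ of labels shared by fixed sets of $u$ and $u'$ leaves is hypergeometric with mean $uu'/n$. Its exponential moments are at most those of the corresponding binomial [10], so $\mathbf Ee^X\le e^{2uu'/n}$. Hence
$$\|(X-k)_+\|_\psi\le1\qquad\text{whenever }k\ge2uu'/n. \tag{3.2}$$

Let $S$ attain $M_n$, with common tree $\tau$. The leaf $0$ attaches to $\tau$ at a point $o$ inside an edge in $T$, and at a point $o'$ in $T'$. If $|S|\le2$, or if the two edges coincide, then $M_n\le R_n$.

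Otherwise, delete the path from $o$ to $o'$ in $\tau$, and let $S_1,S_2,\dots$ be the leaf sets of the components. Each $S_i$ induces the same rooted tree in $T$ and $T'$. Moreover, there are $v,v'$ such that the sets $S_i$ lie in distinct clades $L_i\in\mathcal C(v)$ and in distinct clades $L_i'\in\mathcal C'(v')$.

For powers of two $s,s'\le n$, put $p=ss'/n^2$. Let $Y_{s,s'}$ be the sum of $|S_i|$ over those $i$ with $s\le|L_i|<2s$ and $s'\le|L_i'|<2s'$. We bound it in two ways.

*First bound.* The number of terms in $Y_{s,s'}$ is at most $(N_sN'_{s'})^{1/2}$. By Lemma 12, this has $L^{2q}$ norm at most $C\sqrt q\,p^{-1/4}$.

Consider the clades of $T$ that are maximal among those with fewer than $2s$ leaves. They are disjoint, so at most $n/s$ of them have at least $s$ leaves. Doing the same in $T'$ gives at most $1/p$ pairs of clades. Each $S_i$ counted by $Y_{s,s'}$ lies in the intersection of one such pair.

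Condition on the unlabelled trees with the maximal clades collapsed, and on the sizes of these clades. Their shapes remain independent and uniform. So, given the $X$ labels shared by a pair, the two rooted trees on these labels are independent and uniform. Put $k=\lceil8np\rceil$. Apply (3.1) to the first $\min(X,k)$ shared labels, and (3.2) to the rest. This shows that the rooted agreement of the pair has $\psi$-norm at most $C(1+np)^\beta$.

Taking the maximum over pairs and using Hölder's inequality, we obtain
$$\|Y_{s,s'}\|_q\le Cq^{3/2}p^{-1/4}(1+np)^\beta\log(2/p). \tag{3.3}$$

*Second bound.* Condition on both unlabelled trees. For fixed $v$, the members of $\mathcal C(v)$ with sizes in $[s,2s)$ contain at most $2sN_s$ leaves in all. The same holds in $T'$. Applying (3.2) to each of the at most $n^2$ pairs $(v,v')$ gives
$$Y_{s,s'}\le8npN_sN'_{s'}+W,\qquad\text{where }\|W\|_\psi\le C\log n.$$
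By Lemma 12,
$$\|Y_{s,s'}\|_q\le Cq\,(n\sqrt p+\log n). \tag{3.4}$$

*Summation.* At most $j+1$ pairs $(s,s')$ have $2^{-j-1}<p\le2^{-j}$. So the sum of (3.3) over $p\ge1/n$ is at most
$$Cq^{3/2}n^\beta\sum_{j\ge0}(j+1)^2\,2^{-j(\beta-1/4)}\le Cq^{3/2}n^\beta .$$
Use (3.3) when $n^{-4/3}\le p<1/n$, and (3.4) when $p<n^{-4/3}$. These terms contribute at most $Cq^{3/2}n^{1/3}\log^3n$ in total.

Since $\beta>1/3$, these estimates and (3.1) give $\|M_n\|_q\le Cq^{3/2}n^\beta$ for all $q\ge1$. Markov's inequality, with $q$ a small multiple of $x^{2/3}$, gives the upper tail. ∎

*Proof of Corollary 4.* The upper bound follows from Theorem 2.

For the lower bound, fix $k\ge2$. Grow each rooted tree from its restriction to $[k]$ by inserting the leaves $k+1,\dots,n$ on uniformly chosen edges. The numbers of edges descended from the $2k-1$ original edges form a Pólya urn, and their proportions converge to a Dirichlet$(1/2,\dots,1/2)$ vector.

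For $i\le k$, let $L_i$ and $L'_i$ be the largest clades of $T$ and $T'$ that meet $[k]$ exactly in $i$. For large $n$, with probability bounded below in terms of $k$, the two rooted trees agree on $[k]$ and all these clades have at least $n/(2k)$ leaves. Given this, with probability tending to one, $|L_i\cap L'_i|\ge n/(5k^2)$ for every $i$.

Given the label sets, the rooted trees on these intersections are independent and uniform. By Theorem 3, each intersection contains a rooted common subtree with at least $c(n/(5k^2))^\beta$ leaves with probability at least $1/2$. Substituting these subtrees for the leaves $1,\dots,k$ gives a common subtree of $T$ and $T'$. Thus, with $c$ independent of $k$,
$$\liminf_{n\to\infty}\mathbf P\big(M_n\ge ck^{1-2\beta}n^\beta\big)>0 .$$
As $\beta<1/2$, we may fix $k$ so that $ck^{1-2\beta}n^\beta\ge\mathbf EM_n+n^\beta$ for all $n$. The lower bound on the variance follows. ∎

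## 4. Future directions

The value of $\beta$ remains unknown. Our argument produces it through Fekete's lemma and suggests no closed form. Theorem 1 does show that $\log\mathbf EM_n/\log n=\beta+O(1/\log n)$.

By Theorem 2 and Corollary 4, the sequence $n^{-\beta}M_n$ is tight in $(0,\infty)$ and none of its subsequential limits is constant. We expect it to converge to a function of two independent Brownian trees, but we have not proved this, nor that $n^{-\beta}\mathbf EM_n$ converges.

It is also natural to ask whether the same exponent governs conditioned Bienaymé trees of finite variance, and what replaces it for the general degree sequences of [1]. Step 2 in the proof of Proposition 8 uses binary branching, so trees with vertices of very large degree would need a different notion of compatibility.
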